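\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introconj}[introthm]{Conjecture}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CS}{\mathit{CS}}
\newcommand{\Is}{I^\sharp}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ang}{ang}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\tr}{tr}

\title{Almost all $SU(2)$-abelian surgeries are L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-trivial knot in $S^3$ cannot have $SU(2)$-abelian surgeries of both signs. In particular, a non-trivial amphichiral knot has none. We also prove that an $SU(2)$-abelian surgery on a non-trivial knot is an instanton L-space unless its slope lies in an explicit set, which is independent of the knot and finite in every bounded interval. Neither result assumes that the abelian representations are non-degenerate. The proofs use the Chern--Simons filtration on framed instanton homology.
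\end{abstract}
\maketitle

\section{Introduction}

A three-manifold is \emph{$SU(2)$-abelian} if every homomorphism from its fundamental group to $SU(2)$ has abelian image. Kronheimer and Mrowka strengthened Property P as follows.

\begin{introthm}[\cite{KM04}]\label{thm:KM}
If $K\subset S^3$ is a non-trivial knot and $|r|\le 2$, then $S^3_r(K)$ is not $SU(2)$-abelian.
\end{introthm}

Larger slopes can be $SU(2)$-abelian, as lens space surgeries show. Recall that a rational homology sphere $Y$ is an \emph{instanton L-space} if $\dim \Is(Y)=|H_1(Y)|$. The expected restriction on $SU(2)$-abelian surgeries is the following; see \cite{BS18,BS23}, and \cite{Zhang} for the Heegaard Floer counterpart.

\begin{introconj}\label{conj}
If $K$ is non-trivial and $S^3_r(K)$ is $SU(2)$-abelian, then $S^3_r(K)$ is an instanton L-space.
\end{introconj}

Baldwin and Sivek \cite{BS18,BS23} proved this for $r=p/q$ under the \emph{non-degeneracy} hypothesis that $\Delta_K(\zeta^2)\neq0$ whenever $\zeta^p=1$. This says that the abelian representations are Morse--Bott critical points of the Chern--Simons functional (compare \cite{BN}). It is automatic if $p$ is a prime power or twice a prime power, but such numerators have density zero. The later refinements in \cite{BLSY,LY,GME} also rely on non-degeneracy. Without it, an isolated abelian representation might contribute a large group to Floer homology.

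Conjecture~\ref{conj} predicts that all $SU(2)$-abelian slopes of a non-trivial knot have the same sign. Lin \cite{Lin} showed that any two such slopes satisfy $|p_1q_2-p_2q_1|\le|p_1|+|p_2|$, and that slopes of opposite signs would have to be even integers. To our knowledge the remaining case has stayed open, even for amphichiral knots. Our first result settles it.

\begin{introthm}\label{thm:sign}
Let $K\subset S^3$ be a non-trivial knot. Then either every slope $r\ge0$ or every slope $r\le 0$ has the property that $\pi_1(S^3_r(K))$ admits an irreducible $SU(2)$-representation.
\end{introthm}

\begin{introcor}
No surgery with slope $r\in\Q$ on a non-trivial amphichiral knot is $SU(2)$-abelian.
\end{introcor}

\begin{proof}
For such a knot, $S^3_r(K)$ and $S^3_{-r}(K)$ have isomorphic fundamental groups.
\end{proof}

Our second result removes the non-degeneracy hypothesis from Baldwin and Sivek's theorem for almost every slope.

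\begin{introthm}\label{thm:main}
Let $K\subset S^3$ be a non-trivial knot of genus $g$, and let $r=p/q>0$ be in lowest terms. Suppose that $S^3_r(K)$ is $SU(2)$-abelian and that one of the following holds:
\begin{enumerate}
\item[(i)] $p$ is divisible by a prime power which is at least $(r+1)^4$;
\item[(ii)] $p\ge(2g+1)(r+1)^4$.
\end{enumerate}
Then $S^3_r(K)$ is an instanton L-space, $K$ is fibered and strongly quasipositive, and $r\ge 2g-1$.
\end{introthm}

\begin{introcor}\label{cor:discrete}
There is a set $\mathcal E\subset\Q$, finite in every bounded interval, such that Conjecture~\ref{conj} holds for all knots and all slopes $r\notin\mathcal E$.
\end{introcor}

\begin{proof}
Let $\mathcal E$ consist of the slopes $r=p/q$ with $|r|>2$ such that every prime power dividing $p$ is smaller than $(|r|+1)^4$. If $r\in\mathcal E$ and $|r|\le R$, then $p$ divides the least common multiple of the positive integers below $(R+1)^4$, and $q<|p|/2$. So there are finitely many such slopes. For $r\notin\mathcal E$, apply Theorem~\ref{thm:KM}, or apply Theorem~\ref{thm:main} to $K$ or its mirror.
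\end{proof}

We do not prove Conjecture~\ref{conj} in full. The set $\mathcal E$ is infinite, and Theorem~\ref{thm:main} says nothing about integer slopes.

\subsection{Sketch of the proofs}
The main idea comes from the proof by Daemi, Manolescu and Rozenblyum that nullhomotopic knots are determined by their complements \cite{DMR}. They also face representation varieties that may be degenerate. They never compute what a degenerate component contributes to Floer homology. Instead they filter the framed complex by the values of the Chern--Simons functional, and compare two complexes using a family of holonomy perturbations. We use the same filtration to compare different large perturbations on one three-manifold.

A path in the pillowcase determines a holonomy perturbation. This construction is due to Floer \cite{BD}, and it was applied to surgery problems in \cite{KM04,Lin,SZ,LPZ}. The filtration attaches to each path a list of real numbers, one for each dimension of Floer homology. These \emph{spectral numbers} are critical values, and they change by at most the area swept out when the path moves. This is modeled on spectral invariants in symplectic topology \cite{Vit,Sch}. For earlier uses of filtered instanton homology see \cite{Dae,NST}, and especially \cite{DLME}, which applies it to Dehn surgery.

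An $SU(2)$-abelian slope provides paths that avoid all irreducible representations of the knot group. For such a path the critical values are explicit areas, whether or not the critical points are degenerate. To prove Theorem~\ref{thm:sign}, we find two paths whose critical values are too far apart for the area between them. This forces the Floer homology of the zero-surgery to vanish.

To prove Theorem~\ref{thm:main}, we move a line through a sequence of closely spaced parallel positions. As long as the critical values stay apart, each spectral number must follow a single abelian critical point. That critical point eventually becomes non-degenerate, and at that moment we can bound how many spectral numbers are following it.

\subsection{Organization}
Section~\ref{sec:detect} reduces both theorems to dimension bounds. Section~\ref{sec:filt} defines spectral numbers, and Section~\ref{sec:pillow} studies them for paths in the pillowcase. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:example} illustrates the limits of the argument.

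\section{Instanton homology and detection of L-space knots}\label{sec:detect}

We use complex coefficients. A pair $(Z,w)$, consisting of a closed oriented three-manifold and a $1$-cycle, is \emph{admissible} if $w$ has odd intersection with some closed oriented surface. Such a pair has a relatively $\Z/8$-graded instanton homology $I(Z,w)$, defined using determinant-one gauge transformations \cite{Don}. We normalize framed instanton homology as in \cite{Sca,BS23}, so that
\[
\dim I(Y\#T^3,w\cup S^1)=2\dim\Is(Y,w).
\]
Here $S^1$ is a circle factor of $T^3$. For a rational homology sphere, $\Is(Y)$ has Euler characteristic $|H_1(Y)|$ \cite{Sca}.

Let $n$ be even, and let $w\subset S^3_n(K)$ be the core of the surgery. Floer's exact triangle \cite[Theorem 2.1]{Sca}, together with $\dim\Is(S^3)=1$, gives
\begin{equation}\label{eq:triangle}
\dim\Is(S^3_{n\pm1}(K))\le\dim\Is(S^3_n(K),w)+1.
\end{equation}
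We also need the following result.

\begin{theorem}[{\cite[Theorem 1.15]{BS23}, \cite[Theorems 1.1 and 1.18]{BS21}}]\label{thm:BS}
Let $K$ be a non-trivial knot of genus $g$ with an instanton L-space surgery of positive slope. Then $K$ is fibered and strongly quasipositive, and for coprime $p\ne0$ and $q\ge1$,
\[
\dim\Is(S^3_{p/q}(K))=q(2g-1)+|p-q(2g-1)|.
\]
\end{theorem}

\begin{lemma}\label{lem:detect}
Let $K$ be non-trivial, let $n\ge0$ be even, and suppose that $\dim\Is(S^3_n(K),w)\le n$. Then $K$ satisfies the hypothesis of Theorem~\ref{thm:BS}, and $2g\le n$. In particular, $\Is(S^3_0(K),w)\neq0$ for every non-trivial knot.
\end{lemma}

\begin{proof}
By \eqref{eq:triangle}, $S^3_{n+1}(K)$ is an instanton L-space. If $2g>n$, then $2g-1\ge n+1$, and Theorem~\ref{thm:BS} gives $\dim\Is(S^3_{n-1}(K))\ge n+3$. This contradicts \eqref{eq:triangle}.
\end{proof}

\section{The energy filtration for large perturbations}\label{sec:filt}

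Fix an admissible pair $(Z,w)$. Let $\mathcal B$ be the space of connections with fixed determinant on the associated $U(2)$-bundle, modulo determinant-one gauge transformations. Let $\CS:\mathcal B\to\R/\Z$ be the Chern--Simons functional, normalized so that its group of periods is $\Z$. We perturb it by cylinder functions, working in a Banach space of such perturbations as in \cite[Section 3]{KM11}. This space can be chosen to contain any given countable family of cylinder functions.

Call a perturbation $h$ \emph{allowable} if every critical point of $\CS+h$ is irreducible. This is an open condition, by compactness of the critical sets. Call an allowable $h$ \emph{regular} if, in addition, its critical points and trajectory spaces are cut out transversely. Regular perturbations are dense among allowable ones.

Floer homology is often defined using small perturbations, but smallness serves only to make the perturbation allowable. Indeed, the perturbation terms are uniformly bounded, so the compactness theory is unchanged. Moreover, a solution on $\R\times Z$ with an irreducible limit is itself irreducible. Hence no reducibles occur in the moduli spaces defining the differentials, continuation maps and chain homotopies, even when the interpolating perturbations are not allowable. So every regular $h$ computes $I(Z,w)$, and continuation maps induce isomorphisms. Large perturbations are used in this way in \cite{BD,SZ,LPZ}.

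\begin{prop}\label{prop:spec}
Let $D=\dim I(Z,w)$. One can assign real numbers $c_1(h),\dots,c_D(h)$ to each allowable $h$ so that the following hold.
\begin{enumerate}
\item[(a)] $\inf(h'-h)\le c_i(h')-c_i(h)\le\sup(h'-h)$.
\item[(b)] Each $c_i(h)$ reduces modulo $\Z$ to a critical value of $\CS+h$.
\item[(c)] Let $U\subset\R/\Z$ be open. Suppose that the critical points of $\CS+h$ with values in $U$ form $\ell$ two-spheres, each Morse--Bott non-degenerate. Then at most $2\ell$ of the $c_i(h)$ lie in $U$ modulo $\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Pass to the infinite cyclic cover of $\mathcal B$ on which $\CS$ is real-valued. For regular $h$, grade the critical points in this cover by spectral flow from one fixed pair of a connection and a perturbation. A generator of the deck group changes the grading by $8$. So each critical point in $\mathcal B$ has exactly one lift whose degree lies in $\{0,\dots,7\}$. Let $H_d(h)$ be the homology in degree $d$. Its dimension does not depend on $h$, and these dimensions sum to $D$ over $0\le d\le7$.

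For $1\le j\le\dim H_d(h)$, let $c_{d,j}(h)$ be the least $s$ with the following property: the cycles supported on generators with $\CS+h\le s$ span a subspace of $H_d(h)$ of dimension at least $j$. Enumerate the pairs $(d,j)$ with $0\le d\le 7$ once and for all to obtain $c_1(h),\dots,c_D(h)$. The dimension of this subspace jumps at $s$ by at most the number of degree $d$ generators of value $s$. Therefore, for every $v\in\R/\Z$,
\begin{equation}\label{eq:morse}
\#\{i\mid c_i(h)\equiv v\}\le\#\{\text{critical points of }\CS+h\text{ in }\mathcal B\text{ with value }v\}.
\end{equation}

Let $h$ and $h'$ be regular. The continuation map counts index zero downward gradient trajectories $B(\tau)$ of $\CS+h_\tau$, where
\[
h_\tau=h+\beta(\tau)(h'-h)+\beta_0(\tau)h_0.
\]
Here $\beta$ increases from $0$ to $1$, the function $\beta_0$ is a fixed bump function, and $h_0$ is an arbitrarily small perturbation chosen for transversality. Along a trajectory,
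\[
\frac{d}{d\tau}\big((\CS+h_\tau)(B(\tau))\big)\le(\partial_\tau h_\tau)(B(\tau)).
\]
So the continuation map raises the filtration by at most $\sup(h'-h)+\sup|h_0|\int|\dot\beta_0|$. It preserves degrees and is an isomorphism on homology. Letting $h_0\to0$ gives the upper bound in (a). Exchanging $h$ and $h'$ gives the lower bound.

By (a), each $c_i$ extends continuously to all allowable perturbations, and (a) continues to hold. Property (b) follows from \eqref{eq:morse} and compactness of the critical sets.

For (c), choose an open set $U_0$ with closure in $U$ which contains the values of the spheres and those $c_i(h)$ that lie in $U$. Restrictions of cylinder functions are dense among smooth functions on a compact submanifold of irreducibles \cite[Section 3]{KM11}. So there is a cylinder function $h_1$ whose restriction to each sphere is Morse with two critical points. For small $s>0$, the functional $\CS+h+sh_1$ has exactly $2\ell$ critical points near the spheres, all non-degenerate. By compactness, it has no others with values in $\overline{U_0}$. The same holds for a nearby regular perturbation, and (c) follows from (a) and \eqref{eq:morse}.
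\end{proof}

\section{Paths in the pillowcase}\label{sec:pillow}

\subsection{Representations of the knot group}
Let $E$ be the exterior of $K$, with meridian $\mu$ and Seifert longitude $\lambda$. Every representation $\rho:\pi_1(E)\to SU(2)$ can be conjugated so that
\begin{equation}\label{eq:coords}
\rho(\mu)=\diag(e^{\pi ix},e^{-\pi ix}),\qquad\rho(\lambda)=\diag(e^{2\pi iy},e^{-2\pi iy}),
\end{equation}
with $(x,y)\in[0,1]\times\R$. We say that $\rho$ \emph{lies over} $(x,y)$. The abelian representations lie over the lines $y\in\Z$. Let $\Gamma\subset[0,1]\times\R$ be the set of points over which some non-abelian representation lies. The following facts are standard \cite{KM04}.

\begin{lemma}\label{lem:avoid}
\begin{enumerate}
\item[(a)] There is $\delta_0>0$ such that $\Gamma\subset[\delta_0,1-\delta_0]\times\R$.
\item[(b)] Suppose that $S^3_r(K)$ is $SU(2)$-abelian. Write $a=r/2=P/N$ in lowest terms, with $N>0$. Then $\Gamma$ is disjoint from the lines $y+ax=t$ for all $t\in\frac1N\Z$.
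\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $\rho$ by the character $\mu\mapsto-1$ and conjugating replaces $(x,y)$ by $(1-x,-y)$. So for (a) it suffices to consider small $x>0$. Take a Wirtinger presentation with $s$ generators. Their images are $\cos\pi x+v_k\sin\pi x$ for unit imaginary quaternions $v_k$. Each $v_{k+1}$ is obtained by rotating $v_k$ through $\pm2\pi x$ about some $v_l$, so $|v_{k+1}-v_k|\le2\pi x|v_k-v_l|$. The diameter $d$ of the set $\{v_k\}$ thus satisfies $d\le2\pi xs\,d$. If $2\pi xs<1$, then $d=0$ and $\rho$ is abelian.

For (b), write $r=p/q$. A non-abelian $\rho$ cannot kill $\mu^p\lambda^q$, so $y+ax\notin\frac1q\Z$. If $p$ is even, then $N=q$ and we are done. If $p$ is odd, then $N=2q$. In this case $\rho(\mu^p\lambda^q)=-1$ is also impossible, as we see by multiplying by the same character.
\end{proof}

\subsection{Spectral numbers of a profile}
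Fix an even integer $n$. A \emph{profile} is a continuous function $\Phi:[0,1]\to\R$ which equals $(1-nx)/2$ near $x=0$ and near $x=1$. A \emph{crossing} of $\Phi$ is a point $x$ with $\Phi(x)\in\Z$. The endpoints are never crossings. The \emph{value} of a crossing is
\[
v_\Phi(x)=\int_0^x\Phi(s)\,ds-x\,\Phi(x).
\]
The next proposition contains all the gauge theory needed for the main theorems.

\begin{prop}\label{prop:profile}
Let $D=2\dim\Is(S^3_n(K),w)$. One can assign real numbers $c_1(\Phi),\dots,c_D(\Phi)$ to each profile so that the following hold.
\begin{enumerate}
\item[(a)] For any two profiles $\Phi$ and $\Psi$,
\[
\min_x\int_0^x(\Psi-\Phi)\le c_i(\Psi)-c_i(\Phi)\le\max_x\int_0^x(\Psi-\Phi).
\]
\item[(b)] If the graph of $\Phi$ is disjoint from $\Gamma$, then each $c_i(\Phi)$ is congruent modulo $\Z$ to the value of a crossing.
\item[(c)] Suppose in addition that $\Phi$ is smooth and has finitely many crossings, whose values are distinct modulo $\Z$. If $x$ is a crossing with $\Phi'(x)\ne0$ and $\Delta_K(e^{2\pi ix})\neq0$, then at most four of the $c_i(\Phi)$ are congruent to $v_\Phi(x)$.
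\end{enumerate}
\end{prop}

Part (b) makes no assumption on the Alexander polynomial. The proof occupies the rest of this section. Throughout, $Y=S^3_n(K)$ and $Z=Y\#T^3$.

\subsection{The perturbation on the surgery}
Write $Y=E\cup V$ with $V=S^1\times D^2$, where $S^1\times\{\mathrm{pt}\}=\mu$ and $\{\mathrm{pt}\}\times\partial D^2=\mu^n\lambda$. Fix a non-negative $2$-form $\nu$ with integral one, supported in the interior of $D^2$. Take $w=S^1\times\{z_0\}$ with $z_0$ outside the support of $\nu$, and take the determinant connection to be trivial outside a thin neighborhood of $w$. Away from this neighborhood our connections are $SU(2)$-connections. Projective flatness near $w$ gives holonomy $-1$ around its meridian.

For $u\in SU(2)$, define $\ang u\in[0,1]$ by requiring that the eigenvalues of $u$ be $e^{\pm\pi i\ang u}$. Given a smooth profile $\Phi$, set
\[
\varphi(x)=\int_0^x\Big(\Phi(s)-\frac{1-ns}2\Big)ds,\qquad h_\Phi(B)=\int_{D^2}\varphi\big(\ang\Hol_{S^1\times\{z\}}B\big)\,\nu.
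\]
Since $\varphi$ is constant near $0$ and $1$, the class function $\varphi\circ\ang$ is smooth. So $h_\Phi$ is a cylinder function.

Let $\rho$ be a representation in the form \eqref{eq:coords}, lying over $(x,y)$. Define a connection $B(\rho,y)$ on $Y$ as follows. On $E$ it is flat with holonomy $\rho$. On $V$ it is diagonal, with trace-free part $\diag(i,-i)\,b$, where
\begin{equation}\label{eq:flux}
\int_{S^1\times\{z\}}b=\pi x,\qquad db=2\pi f\nu,\qquad f=y-\frac{1-nx}2.
\end{equation}
The two pieces match because the holonomy angle around $\partial D^2$ is $\pi+2\pi f=n\pi x+2\pi y$. The function $(\rho,y)\mapsto\CS(B(\rho,y))\in\R/\Z$ is continuous, and it does not involve $\Phi$.

The first variation of $\CS$ is $\pm\frac1{4\pi^2}\int\tr(F\wedge\dot B)$. At $B(\rho,y)$ the curvature is supported in $V$. So for a variation which is diagonal on $V$ and changes $x$ at rate $\dot x$, the derivative of $\CS$ is
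\begin{equation}\label{eq:variation}
-f\dot x
\end{equation}
up to a universal sign. We orient $Z$ so that the sign is as displayed. This does not affect the dimension of Floer homology.

By the standard description of holonomy perturbations along a solid torus \cite{BD}, \cite[Section 2]{KM04}, every critical point of $\CS+h_\Phi$ on $Y$ is gauge equivalent to some $B(\rho,y)$. By \eqref{eq:variation}, the condition for $B(\rho,y)$ to be critical is $f=\varphi'(x)$, that is,
\[
y=\Phi(x).
\]
The following is a version of the Kirk--Klassen formula \cite{KK}.

\begin{lemma}\label{lem:value}
There is a constant $C_Y$, independent of $\Phi$, such that the abelian critical point over a crossing $x$ has $\CS+h_\Phi\equiv C_Y+v_\Phi(x)$ modulo $\Z$.
\end{lemma}

\begin{proof}
Let $\rho_s$ be the diagonal representation with $\rho_s(\mu)=\diag(e^{\pi is},e^{-\pi is})$, and let $j\in\Z$. Integrating \eqref{eq:variation} along the path $B(\rho_s,j)$ gives
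\[
\CS(B(\rho_x,j))=\CS(B(\rho_0,j))-\int_0^x\Big(j-\frac{1-ns}2\Big)ds.
\]
Take $j=\Phi(x)$ and add $\varphi(x)$. The result is $\CS(B(\rho_0,j))+v_\Phi(x)$.

It remains to see that $\CS(B(\rho_0,j))$ is independent of $j$. This connection is trivial on $E$ and has trivial holonomy along the circles $S^1\times\{z\}$. Up to gauge, it is therefore pulled back from a fixed $U(2)$-bundle on $S^2=D^2/\partial D^2$ by the collapse map $Y\to S^2$. The Chern--Weil form of a path of such connections is pulled back from $[0,1]\times S^2$, so it vanishes.
\end{proof}

\subsection{The perturbation on the three-torus}
The pair $(T^3,S^1)$ has two projectively flat connections, both irreducible and non-degenerate. They have holonomies $+1$ and $-1$ in the $S^1$ direction. They are exchanged by an $SO(3)$ gauge transformation whose mapping torus has $w_2^2\equiv2\pmod4$, so their Chern--Simons invariants differ by $1/2$. This would determine the critical values on $Z$ only modulo $\frac12\Z$. A second perturbation removes the ambiguity.

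For small $\eta>0$, choose a smooth function $\psi_\eta$ on $[0,1]$, constant near the endpoints, with
\[
\psi_\eta(0)=0,\qquad\psi_\eta(1)=\tfrac12-\eta,\qquad0\le\psi_\eta'<\tfrac12.
\]
Then $|\psi_\eta(x)-x/2|\le\eta$ for all $x$. Let $g_\eta$ be the cylinder function defined by $\psi_\eta\circ\ang$ on a tubular neighborhood of $S^1\subset T^3$.

\begin{lemma}\label{lem:torus}
The critical points of $\CS+g_\eta$ on $(T^3,S^1)$ are the two projectively flat connections. They remain non-degenerate, and their values are $C_T$ and $C_T-\eta$ modulo $\Z$, for a constant $C_T$.
\end{lemma}

\begin{proof}
The complement of the neighborhood is $F\times S^1$, where $F$ is a punctured torus. At a critical point, the holonomy angle around $\partial F$ is $\pi\pm2\pi\psi_\eta'(x)$ for some $x$. This is not a multiple of $2\pi$, so the representation of $\pi_1(F)$ is non-abelian. Hence the holonomy around $S^1$ is central. Since $\psi_\eta$ is constant near $0$ and $1$, the perturbation is locally constant near such a connection. The two values differ by $\frac12+\psi_\eta(1)=1-\eta$.
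\end{proof}

\subsection{Critical points on the connected sum}
Form $Z$ away from the supports of the two perturbations. A critical point of $\CS+h_\Phi+g_\eta$ on $Z$ consists of a critical point on each summand and a gluing parameter. Its value is the sum of the two values, up to a fixed constant. It is irreducible by Lemma~\ref{lem:torus}, so $h_\Phi+g_\eta$ is allowable. The abelian critical point over a crossing gives two copies of $SO(3)/U(1)=S^2$.

\begin{lemma}\label{lem:bott}
If $x$ is a crossing of a smooth profile, with $\Phi'(x)\neq0$ and $\Delta_K(e^{2\pi ix})\neq0$, then these two spheres are Morse--Bott non-degenerate.
\end{lemma}

\begin{proof}
Let $B$ be the abelian critical point on $Y$. We first show that every solution $\xi$ of the linearized critical point equation at $B$ is $d_B$-exact. The adjoint bundle splits as $\R\oplus L$, where the complex line bundle $L$ has holonomy $e^{2\pi ix}\ne1$ around $\mu$. The linearized equation respects this splitting. Its perturbation term depends only on the component of $\xi|_V$ in the $S^1$ direction.

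Suppose that $\xi$ takes values in $L$. The covariant derivative along each circle $S^1\times\{z\}$ is invertible. After subtracting an exact form, we may thus assume that the $S^1$ component of $\xi|_V$ vanishes. The equation on $V$ becomes $d_B\xi=0$. It implies that $\xi$ is parallel along these circles, so $\xi|_V=0$. On $E$ the form $\xi$ is closed, and $H^1(E;L)=0$ because $\Delta_K(e^{2\pi ix})\ne0$. Since $H^0(\partial E;L)=0$, the primitives on $E$ and $V$ agree on the boundary. So $\xi$ is exact.

Suppose that $\xi$ is real, and put $\dot x(z)=\frac1\pi\int_{S^1\times\{z\}}\xi$. The equation says that $d\xi=0$ on $E$ and $d\xi=2\pi\varphi''(x)\,\dot x(z)\,\nu$ on $V$. By Stokes' theorem, $\dot x$ is constant. Since $\lambda$ bounds in $E$, integration over a meridian disk of $V$ gives $n\pi\dot x=2\pi\varphi''(x)\dot x$. This reads $\Phi'(x)\dot x=0$, so $\dot x=0$. Thus $\xi$ is closed and has zero period on $\mu$, which generates $H_1(Y)$. So $\xi$ is exact.

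On $T^3$ the zeroth and first twisted cohomology groups vanish. The Mayer--Vietoris sequence for the connected sum now identifies the kernel of the Hessian on $Z$ with $\mathfrak{su}(2)/\mathfrak u(1)$. This is the tangent space of the sphere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Normalize $\CS$ on $Z$ so that the two spheres over a crossing $x$ have values $v_\Phi(x)$ and $v_\Phi(x)-\eta$. This is possible by Lemmas~\ref{lem:value} and \ref{lem:torus}. Given a profile $\Phi$, choose smooth profiles $\Phi_k$ converging uniformly to $\Phi$, and choose $\eta_k\to0$. Define
\[
c_i(\Phi)=\lim_{k\to\infty}c_i(h_{\Phi_k}+g_{\eta_k}).
\]
By Proposition~\ref{prop:spec}(a), the limit exists, is independent of the choices, and satisfies (a).

For (b), Proposition~\ref{prop:spec}(b) realizes $c_i(h_{\Phi_k}+g_{\eta_k})$ as the value of a critical point whose restriction to $Y$ is $B(\rho_k,\Phi_k(x_k))$. After passing to a subsequence, $x_k\to x$ and $\rho_k\to\rho$, where $\rho$ lies over $(x,\Phi(x))$. This point is not in $\Gamma$, so $\rho$ is abelian and $x$ is a crossing. By continuity of $\CS(B(\rho,y))$ and the computation in Lemma~\ref{lem:value}, the critical values converge to $v_\Phi(x)$ modulo $\Z$.

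For (c), take $\Phi_k=\Phi$. Choose an open arc $U$ around $v_\Phi(x)$ whose closure contains the value of no other crossing. For small $\eta$, the critical points with values in $U$ are the two spheres of Lemma~\ref{lem:bott}. By Proposition~\ref{prop:spec}(c), at most four of the numbers $c_i(h_\Phi+g_\eta)$ lie in $U$. Now let $\eta\to0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Slopes of opposite signs}
We start with a vanishing criterion. In the criterion of \cite{KM04}, the path must avoid the abelian representations altogether. Here the paths may touch them, even at roots of the Alexander polynomial.

\begin{lemma}\label{lem:two}
Suppose that $\ell_-:[0,1]\to[0,1)$ and $\ell_+:[0,1]\to(0,1]$ are continuous, that $\ell_-\le\ell_+$, and that both graphs are disjoint from $\Gamma$. Then $K$ is trivial.
\end{lemma}

\begin{proof}
Take $n=0$. Choose a cutoff function $\chi:[0,1]\to[0,1]$ which vanishes near the endpoints and equals $1$ on $[\delta_0,1-\delta_0]$. The profiles $\Phi_\pm=(1-\chi)/2+\chi\ell_\pm$ have graphs disjoint from $\Gamma$, by Lemma~\ref{lem:avoid}(a). They satisfy $\Phi_-\le\Phi_+$, $0\le\Phi_-<1$ and $0<\Phi_+\le1$.

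Suppose that $K$ is non-trivial. Then $D>0$ by Lemma~\ref{lem:detect}, so $c_1$ is defined. Every crossing of $\Phi_-$ is at height $0$, and every crossing of $\Phi_+$ is at height $1$. By Proposition~\ref{prop:profile}(b), there are crossings $x_\pm$ with
\[
c_1(\Phi_-)\equiv A_-:=\int_0^{x_-}\Phi_-,\qquad c_1(\Phi_+)\equiv-A_+:=-\int_0^{x_+}(1-\Phi_+)
\]
modulo $\Z$. Both profiles equal $1/2$ near the endpoints, so
\[
0<A_-<\int_0^1\Phi_-,\qquad0<A_+<\int_0^1(1-\Phi_+).
\]
Put $S=\int_0^1(\Phi_+-\Phi_-)$. Adding these inequalities gives $S<1-A_--A_+<1$. So $c_1(\Phi_+)-c_1(\Phi_-)$ is congruent to a number in $(S,1)$. But by Proposition~\ref{prop:profile}(a) it lies in $[0,S]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Suppose that $r_1\ge0\ge r_2$ are both $SU(2)$-abelian slopes. If one of them is zero, apply Lemma~\ref{lem:two} to $\ell_-=0$ and $\ell_+=1$. Otherwise write $r_1=2a$ and $r_2=-2b$ with $a,b>0$. By Lemma~\ref{lem:avoid}(b), $\Gamma$ is disjoint from the two families of lines
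\begin{equation}\label{eq:grid}
y+ax\in\Z,\qquad y-bx\in\Z.
\end{equation}
Put $\theta=b/(a+b)$ and $x_k=k/(a+b)$ for $k\in\Z$. A point $(x_k,y)$ with $y\equiv k\theta\pmod\Z$ lies on a line of each family.

Let $\ell_-(x_k)$ be the representative of $k\theta$ in $[0,1)$, and let $\ell_+(x_k)$ be its representative in $(0,1]$. Extend both functions linearly between these points. Each increment from $x_k$ to $x_{k+1}$ is $\theta$ or $\theta-1$, so each linear piece has slope $b$ or $-a$. Thus both graphs lie in the union of the lines \eqref{eq:grid}. Their restrictions to $[0,1]$ satisfy the hypotheses of Lemma~\ref{lem:two}, so $K$ is trivial.
\end{proof}

\subsection{Moving to a non-degenerate representation}
Theorem~\ref{thm:main} follows from the next statement. In the notation of Lemma~\ref{lem:avoid}, non-degeneracy means that no $P$-th root of unity is a root of $\Delta_K$. We need only that the non-roots are reasonably dense.

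\begin{theorem}\label{thm:dense}
Let $K$ be non-trivial, and let $S^3_r(K)$ be $SU(2)$-abelian with $r>0$. Write $r/2=P/N$ in lowest terms. Suppose that there is a real number $m\ge(r+1)^4/2$ such that every open interval of length greater than $1/m$ contains a point $x\in\frac1P\Z$ with $\Delta_K(e^{2\pi ix})\ne0$. Then the conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}

\begin{proof}
Put $a=r/2$ and $\eps=1/N$, so that $a\in\eps\Z$. The hypothesis forces $m\le P$. Hence
\begin{equation}\label{eq:eps}
\eps=\frac aP\le\frac am\le\frac r{(r+1)^4}\le\frac14.
\end{equation}
Let $k\ge0$ be the integer with $a-\frac12<k\le a+\frac12$, and take $n=2k$. The conditions
\begin{equation}\label{eq:window}
0<t<1,\qquad0<t-a+k<1
\end{equation}
define an open interval of length at least $1/2$. Fix an open subinterval $I$ of length $1/2$.

\smallskip
\emph{The profiles.} Choose $0<\delta<\min(\delta_0,\frac12)$ with $(a+k)\delta<\eps$. Choose a smooth cutoff $\chi:[0,1]\to[0,1]$ which vanishes near the endpoints and equals $1$ on $[\delta,1-\delta]$. For $t\in I\cap\eps\Z$, set
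\[
\Phi_t(x)=(1-\chi(x))\big(\tfrac12-kx\big)+\chi(x)(t-ax).
\]
By Lemma~\ref{lem:avoid}, its graph is disjoint from $\Gamma$. Since $\int_0^x(\Phi_{t+\eps}-\Phi_t)=\eps\int_0^x\chi$, Proposition~\ref{prop:profile}(a) gives
\begin{equation}\label{eq:step}
0\le c_i(\Phi_{t+\eps})-c_i(\Phi_t)\le\eps.
\end{equation}

For these values of $t$, both quantities in \eqref{eq:window} lie in $[\eps,1-\eps]$. By the choice of $\delta$, the profile $\Phi_t$ takes values in $(0,1)$ on $[0,\delta]$, and in $(-k,1-k)$ on $[1-\delta,1]$. So it has exactly $k$ crossings,
\[
x_j(t)=\frac{t+j}a\in(\delta,1-\delta),\qquad j=0,\dots,k-1,
\]
with $\Phi_t(x_j(t))=-j$. At each of them $\Phi_t'=-a\ne0$. Their values are
\[
v_j(t)=\frac{(t+j)^2}{2a}+\kappa(t),\qquad\kappa(t)=\int_0^\delta\big(\Phi_t(x)-t+ax\big)\,dx.
\]
When $t$ increases by $\eps$, the first term increases by an amount in $(\eps\delta,\eps)$, and $\kappa$ decreases by at most $\eps\delta$. Therefore
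\begin{equation}\label{eq:vstep}
0\le v_j(t+\eps)-v_j(t)\le\eps.
\end{equation}

\smallskip
\emph{An interval without collisions.} For $j\neq l$, the difference
\[
v_j(t)-v_l(t)=\frac{(j-l)(2t+j+l)}{2a}
\]
makes sense for all $t\in I$. Call $t\in I$ a \emph{collision} if one of these differences is within $\eps$ of an integer. Each difference is affine in $t$, and its slope has absolute value in $[1/a,1)$, because $k-1<a$. So it varies by less than $1/2$ on $I$. Since $\eps\le1/4$, it comes within $\eps$ of at most one integer, and it does so on an interval of length at most $2a\eps$.

There are $M=k(k-1)/2\le a^2/2$ pairs $\{j,l\}$. By \eqref{eq:eps}, the complement of the collisions in $I$ has total length at least $\frac12-2Ma^2/m$. It has at most $M+1$ components. Now
\[
4Ma^2+2(M+1)a\le2a^4+a^3+2a=\frac{r^4}8+\frac{r^3}8+r<m.
\]
It follows that one component $J$ is an open interval of length greater than $a/m$. In particular, $J$ meets $\eps\Z$.

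\smallskip
\emph{Each spectral number follows one crossing.} For $t\in J\cap\eps\Z$, the values $v_j(t)$ are distinct modulo $\Z$. By Proposition~\ref{prop:profile}(b), each index $i$ has a unique \emph{label} $j$ at time $t$ with $c_i(\Phi_t)\equiv v_j(t)$. Suppose that $t+\eps\in J$, and that the label of $i$ at time $t+\eps$ is $l$. By \eqref{eq:step} and \eqref{eq:vstep}, the difference $v_l(t+\eps)-v_j(t+\eps)$ is within $\eps$ of an integer. Since $t+\eps$ is not a collision, $l=j$. So the label of $i$ is constant on $J\cap\eps\Z$.

\smallskip
\emph{Counting.} Fix a label $j$. The interval $(J+j)/a$ has length greater than $1/m$, so it contains some $x\in\frac1P\Z$ with $\Delta_K(e^{2\pi ix})\neq0$. The time $t=ax-j$ lies in $J\cap\eps\Z$, and $x_j(t)=x$. By Proposition~\ref{prop:profile}(c), at most four indices have label $j$ at this time. Since labels are constant and there are $k$ of them, $D\le4k$. That is,
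\[
\dim\Is(S^3_n(K),w)\le n.
\]
By Lemma~\ref{lem:detect}, Theorem~\ref{thm:BS} applies to $K$, and $2g\le n\le r+1$. So $K$ is fibered and strongly quasipositive, and $r\ge2g-1$. The formula in Theorem~\ref{thm:BS} then shows that $S^3_r(K)$ is an instanton L-space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $P$ is $p$ or $p/2$. In case (i), $P$ has a divisor $m\ge(r+1)^4/2$ which is a prime power or $1$. No $m$-th root of unity is a root of $\Delta_K$. Indeed, $\Delta_K(1)=\pm1$, whereas a cyclotomic polynomial of prime power order takes a prime value at $1$. Every open interval of length greater than $1/m$ contains a multiple of $1/m$, so Theorem~\ref{thm:dense} applies.

In case (ii), take $m=P/(2g+1)\ge(r+1)^4/2$. An open interval of length greater than $1/m$ contains $2g+1$ consecutive multiples of $1/P$. Either one of them is an integer, or they determine $2g+1$ distinct roots of unity. Since $\Delta_K(1)\neq0$ and $\Delta_K$ has at most $2g$ roots, Theorem~\ref{thm:dense} applies again.
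\end{proof}

\section{An example illustrating why collisions matter}\label{sec:example}

The collisions in the proof of Theorem~\ref{thm:dense} can reflect actual families of irreducible representations. For the right-handed trefoil,
\[
\Gamma=\big\{(x,y)\ \big|\ \tfrac16<x<\tfrac56,\ \ y+3x\in\tfrac12+\Z\big\}.
\]
The slopes $r=6+1/q$ give lens spaces, and for $q\ge2$ we have $k=3$. The values $v_0(t)$ and $v_2(t)$ differ by exactly $1$ at $t=a/2-1$. At that time the corresponding crossings are at $x=\frac12\mp\frac1a$. As $q\to\infty$, they converge to $\frac16$ and $\frac56$, the two ends of an arc of $\Gamma$. So this collision occurs just as the moving line passes an arc of irreducibles joining two abelian representations.

Our argument needs many parallel lines between successive collisions, and this is where the size of the slope enters. For an even integer slope we have $\eps=1$, so \eqref{eq:step} places no restriction on the critical values modulo $\Z$. Theorem~\ref{thm:sign} covers these slopes because it has two transverse families of lines to work with. The method does not decide whether a single degenerate $SU(2)$-abelian surgery of large integer slope must be an L-space.

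\end{document}
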